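\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}

\title{The packing threshold for semi-crosses, and tilings without a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A semi-cross in $\Z^n$ consists of a point and $n$ arms in the positive coordinate directions, of lengths $k_1\ge\dots\ge k_n$. For every fixed $n\ge3$, we determine when its translates can be packed with density $k_1^{-o(1)}$: this happens if and only if $k_2k_3\le k_1^{1+o(1)}$. The packings are not assumed to be lattice packings. The main step is a sharp result on Stein's monotone matrices: an $N\times N$ monotone matrix with $N^{2-o(1)}$ filled cells has $N^{2-o(1)}$ distinct entries. We also show that if the semi-cross with all arms of length $k$ tiles $\Z^n$, then $k\le 3n+O(1)$, and that Stein's lattice bound $k\le n-2$ holds for every tiling with $n\ge 3$ for which $nk+1$ has a prime factor larger than $k$.
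\end{abstract}

\section{Introduction}

Packings and tilings by semi-crosses were studied systematically by Stein and his collaborators \cite{HS1984,HS1986,S1984,SS1994}. In coding terms, they are codes correcting one asymmetric error of limited magnitude. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$. For positive integers $k_1\ge\dots\ge k_n$, the \emph{semi-cross} with these arm lengths is
\[
\B(k_1,\dots,k_n)=\{0\}\cup\{me_i:\ 1\le i\le n,\ 1\le m\le k_i\}.
\]
If all arms have length $k$, it is the error ball $\B(n,1,k,0)$.

A set $C\subseteq\Z^n$ of centers defines a \emph{packing} by $\B$ if the translates $c+\B$, $c\in C$, are pairwise disjoint, and a \emph{tiling} if they partition $\Z^n$. We speak of a lattice packing or tiling when $C$ is a subgroup. The density of a packing is the upper density of $C+\B$ in the cubes $[-R,R]^n$. We write $\Delta(k_1,\dots,k_n)$ for the supremum of the densities of all packings by $\B(k_1,\dots,k_n)$.

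In the lattice case, both problems become questions on finite abelian groups. The set $S(k)=\{1,\dots,k\}$ \emph{splits} such a group if there are $s_1,\dots,s_n$ in it for which the elements $ms_i$, $m\in S(k)$, list each nonzero element exactly once. Splittings correspond to lattice tilings by $\B(n,1,k,0)$, and they obey the following bound.

\begin{theorem}\cite[Chapter 4, Theorem 3]{SS1994}\label{stein}
If $n\ge3$ and $S(k)$ splits an abelian group of order $nk+1$, then $k\le n-2$.
\end{theorem}

Using this bound, Leung and Zhang \cite{LZ} recently proved Woldar's conjecture \cite{W1995}: if $S(k)$ splits a group whose order has no prime factor larger than $k$, then the group is cyclic of order $1$, $k+1$ or $2k+1$. As for packings, Hickerson and Stein \cite{HS1986} showed that for fixed $n\ge3$ the best lattice packings by $\B(n,1,k,0)$ have density of order $k^{-1/2}$.

In this paper, we drop the lattice assumption. The packing problem then leads to the following notion.

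\begin{definition}
A finite set $A\subset\Z^3$ is \emph{monotone} if, whenever two distinct points of $A$ agree in one coordinate, one of them is strictly larger than the other in both remaining coordinates.
\end{definition}

Writing $z$ in the cell $(x,y)$ for each $(x,y,z)\in A$, we obtain a \emph{monotone matrix}. This is a partially filled matrix in which the entries increase along rows and columns, and the cells holding any given entry form a strictly increasing chain. Monotone sets are also known as tripod packings and as $2$-comparable sets of triples.

Previous work has concentrated on equal arms, that is, on the largest size $f(k)$ of a monotone subset of $\{1,\dots,k\}^3$. Clearly $f(k)\le k^2$. Tiskin \cite{T07} proved that $f(k)=o(k^2)$, and Loh's argument \cite{Loh}, based on the triangle removal lemma, gives $f(k)\le k^2/\exp(\Omega(\log^*k))$. Gowers and Long \cite{GL} showed that $f(k)\ge k^{1.546}$ for arbitrarily large $k$. They also saved a power of $k$ in the upper bound, but only for sets satisfying an additional acyclicity condition.

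Our main result is the following inequality.

\begin{theorem}\label{mainthm}
Let $0<\eta\le1$ and $\delta=10^{-8/\eta}$. If the three coordinates of a monotone set $A$ take at most $a$, $b$ and $c$ values respectively, then
\[
|A|\le (ab)^{1-\delta}\,c^{(1+\eta)\delta}.
\]
\end{theorem}

The factor $1+\eta$ cannot be replaced by a number less than $1$, as a full matrix with distinct entries shows. With $\rho=|A|/(ab)$, the inequality reads $c^{1+\eta}\ge\rho^{(1-\delta)/\delta}|A|$. Letting $\eta$ tend to $0$ slowly, we get the following.

\begin{corollary}\label{cor1}
An $N\times N$ monotone matrix with $N^{2-o(1)}$ filled cells has $N^{2-o(1)}$ distinct entries.
\end{corollary}

Theorem~\ref{mainthm} locates the threshold for dense packings in every dimension.

\begin{theorem}\label{packthm}
Let $n\ge3$, $k_1\ge\dots\ge k_n\ge1$, $0<\eta\le1$ and $\delta=10^{-8/\eta}$. Then
\[
\frac{k_1}{k_1+n\cdot n!\,k_2k_3}\ \le\ \Delta(k_1,\dots,k_n)\ \le\ n\left(\frac{(k_1+1)^{1+\eta}}{(k_2+1)(k_3+1)}\right)^{\delta}.
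\]
Consequently, for fixed $n$ and $k_1\to\infty$, we have $\Delta(k_1,\dots,k_n)=k_1^{-o(1)}$ if and only if $k_2k_3\le k_1^{1+o(1)}$.
\end{theorem}

In particular, the density decays like a power of $k$ when all arms have length $k$. The threshold, however, lies well beyond that case. By the product construction in \cite{GL}, a bound $f(k)\le k^\alpha$ for all $k$ amounts to $|A|\le(abc)^{\alpha/3}$. Since $\alpha\ge1.546$, for $a=b=N$ such a bound is trivial once $c\ge N^{1.89}$, whatever the true value of $\alpha$ is. Nor does the removal lemma approach reach Corollary~\ref{cor1}. It uses only that each entry occupies an induced matching, and Alon, Moitra and Sudakov \cite{AMS} constructed nearly complete graphs on $N$ vertices that decompose into $N^{1+o(1)}$ induced matchings.

For tilings, we extend Theorem~\ref{stein} as follows.

\begin{theorem}\label{tilethm}
Let $n\ge3$, and suppose that $\B(n,1,k,0)$ tiles $\Z^n$, not necessarily by a lattice.
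\begin{itemize}
\item[(a)] If $n\ge4$, then $k+1<3n(n-1)/(n-3)$.
\item[(b)] If $nk+1$ has a prime factor larger than $k$, then $k\le n-2$.
\end{itemize}
\end{theorem}

When $k+1$ is prime, $S(k)$ splits $\Z_{k+1}^2$, which gives a tiling with $k=n-2$. Hence the linear order in (a) is best possible.

Some questions remain open. We do not determine the exponent of $f(k)$, and we do not know whether Theorem~\ref{mainthm} holds with $\eta=0$ for some $\delta>0$. We also do not know whether the hypothesis in Theorem~\ref{tilethm}(b) can be removed.

\section{Proof of Theorem~\ref{mainthm}}

We pass to a probability distribution that violates an entropy form of the theorem as strongly as possible. Its first two coordinates turn out to be nearly independent. This forces the cells with a common entry to lie along a row or a column of a coarse grid, and then a suitable partition of the grid contradicts extremality.

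Several ingredients are known. Lexicographic products and induction over sub-boxes are used in \cite{GL}. The entropy form is that of a Brascamp--Lieb inequality \cite{CC}, and the passage from such an inequality to a correlation bound goes back to \cite{AG}. The final partition was suggested by binary space partitions of disjoint axis-parallel segments \cite{PY}.

We write $H$ for Shannon entropy, with natural logarithms, and $I(\,\cdot\,;\,\cdot\,)$ for mutual information. Fix $\eta$ and $\delta$ as in the theorem, and put
\[
\theta_1=\theta_2=1-\delta,\qquad \theta_3=(1+\eta)\delta,\qquad L=\lfloor 3\cdot144^{1/\eta}\rfloor .
\]
Then $\theta_i+\theta_j\ge1$ for $i\ne j$. Since $L^3\le(27\cdot144^3)^{1/\eta}$ and $27\cdot 144^3<0.81\cdot10^8$, we have
\begin{equation}\label{par}
L\ge432,\qquad L>2\cdot144^{1/\eta},\qquad \frac{\delta}{1-\delta}\le L^{-3}.
\end{equation}
For a random point $T=(X_1,X_2,X_3)=(X,Y,Z)$ with distribution $\mu$ on a monotone set, define
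\[
\Phi(\mu)=H(T)-\theta_1H(X)-\theta_2H(Y)-\theta_3H(Z).
\]
Suppose that the theorem is false. Then the uniform distribution on a counterexample has $\Phi>0$.

\begin{lemma}\label{extremal}
There is a distribution $\mu$ whose support $A$ is monotone and which has the following properties.
\begin{itemize}
\item[(a)] Each value of $X$, $Y$ or $Z$ has probability at most $L^{-3}$.
\item[(b)] If $\Pr[X\in U,\ Y\in V]=0$, then $\Pr[X\in U]\Pr[Y\in V]\le L^{-6}$.
\item[(c)] Every function $B$ of $T$ satisfies $\sum_{i=1}^3\theta_iI(X_i;B)\le H(B)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A_0$ be a counterexample. Regard an element of $A_0^N$ as a triple of words of length $N$, and order the words in each coordinate lexicographically. If two distinct elements have the same word in one coordinate, then the first position at which they differ decides both other coordinates in the same direction. Thus $A_0^N$ is monotone, after the words are relabeled by integers. As $\Phi$ is additive on product distributions, we can choose $N$ so that some distribution on $A_0^N$ has $\Phi\ge3\log L$.

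Let $\mu$ maximize $\Phi$ among all distributions on $A_0^N$. Let $A$ be its support and $\mu_1,\mu_2,\mu_3$ its marginals.

(a) By the Lagrange condition, $-\log\mu(t)+\sum_i\theta_i\log\mu_i(t_i)$ is constant for $t=(t_1,t_2,t_3)\in A$. Averaging shows that the constant is $\Phi(\mu)$. Hence
\[
\mu(x,y,z)\le L^{-3}\mu_1(x)^{\theta_1}\mu_2(y)^{\theta_2}\mu_3(z)^{\theta_3}\qquad\text{for }(x,y,z)\in A.
\]
Put $\lambda=\theta_2/(\theta_2+\theta_3)$. Since $\theta_2+\theta_3\ge1$, the right side is at most
\[
L^{-3}\mu_2(y)^{\lambda}\mu_3(z)^{1-\lambda}\le L^{-3}\bigl(\lambda\mu_2(y)+(1-\lambda)\mu_3(z)\bigr).
\]
Among the points of $A$ with a given first coordinate $x$, each $y$ and each $z$ occurs at most once. Summing over these points gives $\mu_1(x)\le L^{-3}$. The other two coordinates are treated in the same way.

(b) Let $g$ be a real function on $A$ with $\E g=0$. For small $|\tau|$, the measure $(1+\tau g)\mu$ is a distribution on $A$. The second derivative of $\Phi$ at $\tau=0$ is not positive, which says that
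\begin{equation}\label{second}
\sum_{i=1}^3\theta_i\,\E\bigl[(\E[g\mid X_i])^2\bigr]\le \E[g^2].
\end{equation}
Let $p=\Pr[X\in U]$ and $q=\Pr[Y\in V]$. We may assume that $pq>0$, and then $p,q<1$. Set
\[
u=\frac{1_{X\in U}-p}{\sqrt{p(1-p)}},\qquad v=\frac{q-1_{Y\in V}}{\sqrt{q(1-q)}},\qquad \gamma=\E[uv].
\]
Both $u$ and $v$ have mean $0$ and variance $1$, and the hypothesis gives $\gamma\ge\sqrt{pq}$. Take $g=u+v$. Then $\E[g^2]=2(1+\gamma)$. By the Cauchy--Schwarz inequality,
\[
\E\bigl[(\E[g\mid X])^2\bigr]\ge(\E[gu])^2=(1+\gamma)^2,
\]
and the same holds with $Y$ in place of $X$. Now \eqref{second} yields $(1-\delta)(1+\gamma)\le1$. By \eqref{par}, $\sqrt{pq}\le\gamma\le L^{-3}$.

(c) Let $\mu_B$ be the conditional distribution of $T$ given $B$. By the chain rule,
\[
\Phi(\mu)=\E\,\Phi(\mu_B)+H(B)-\sum_{i=1}^3\theta_iI(X_i;B).
\]
Since $\Phi(\mu_B)\le\Phi(\mu)$ for every value of $B$, the claim follows.
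\end{proof}

We keep this $\mu$ and $A$ for the rest of the section. The next lemma says that $Z$ nearly separates two opposite quadrants of the $(X,Y)$-plane.

\begin{lemma}\label{quadrant}
For all $s,t\in\Z+\frac12$, there exists $r\in\Z+\frac12$ such that the sets
\begin{align*}
O_r^+&=\{(x,y,z)\in A:\ x<s,\ y<t,\ z>r\},\\
O_r^-&=\{(x,y,z)\in A:\ x>s,\ y>t,\ z<r\}
\end{align*}
satisfy $\mu(O_r^+\cup O_r^-)\le3L^{-3}$.
\end{lemma}

\begin{proof}
First let $r$ be arbitrary. Let $U$ be the set of first coordinates occurring in $O_r^+$, and $V$ the set of second coordinates occurring in $O_r^-$. Suppose that $(x,y,z)\in A$ with $x\in U$ and $y\in V$. There is a point $(x,y',z')\in O_r^+$, and $y'<t<y$ forces $z>z'>r$. There is also a point $(x'',y,z'')\in O_r^-$, and $x<s<x''$ forces $z<z''<r$. This is impossible, so Lemma~\ref{extremal}(b) applies to $U$ and $V$. It gives $\mu(O_r^+)\mu(O_r^-)\le L^{-6}$. Therefore,
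\begin{equation}\label{min}
\min\{\mu(O_r^+),\mu(O_r^-)\}\le L^{-3}\qquad\text{for every }r.
\end{equation}

Let $z_0$ be the smallest value of $Z$, and choose the least $r\ge z_0-\frac12$ with $\mu(O_r^+)\le L^{-3}$. If $r=z_0-\frac12$, then $O_r^-$ is empty. Otherwise $\mu(O_{r-1}^+)>L^{-3}$, so $\mu(O_{r-1}^-)\le L^{-3}$ by \eqref{min}. Lemma~\ref{extremal}(a) then gives $\mu(O_r^-)\le2L^{-3}$.
\end{proof}

We now divide the matrix into an $L\times L$ grid of \emph{blocks}. A point $(x,y,z)\in A$ is placed in the block $(i,j)$, where
\[
i=\lceil L\Pr[X\le x]\rceil,\qquad j=\lceil L\Pr[Y\le y]\rceil .
\]
The blocks with a given $i$ form a \emph{column}, and those with a given $j$ form a \emph{row}. Note that $i$ is a nondecreasing function of $x$, and $j$ is a nondecreasing function of $y$. By Lemma~\ref{extremal}(a), each row and each column has probability at most $1/L+L^{-3}\le2/L$.

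For $1\le i,j<L$, choose $s_i,t_j\in\Z+\frac12$ such that the first $i$ columns consist of the points with $x<s_i$, and the first $j$ rows consist of the points with $y<t_j$. Apply Lemma~\ref{quadrant} to every pair $(s_i,t_j)$, and let $E$ be the union of the resulting sets $O_r^+\cup O_r^-$. Then
\begin{equation}\label{exc}
\mu(E)\le 3/L.
\end{equation}
The points of $A\setminus E$ are called \emph{good}. If good points $(x,y,z)$ and $(x',y',z')$ lie in blocks $(i,j)$ and $(i',j')$, then the threshold $r$ chosen for $(s_i,t_j)$ shows that
\begin{equation}\label{order}
i<i'\ \text{ and }\ j<j'\quad\Longrightarrow\quad z<z'.
\end{equation}

\begin{lemma}\label{partition}
The blocks can be partitioned into at most $2L$ parts such that
\begin{itemize}
\item[(a)] each part is contained in one row or in one column;
\item[(b)] for every $z$, the good points with third coordinate $z$ meet at most three parts.
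\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma_z$ be the set of blocks containing a good point with third coordinate $z$. Suppose that $(i,j),(i',j')\in\Gamma_z$ with $i<i'$. Then $j<j'$ is excluded by \eqref{order}, and $j>j'$ is excluded because $A$ is monotone. Thus any two blocks of $\Gamma_z$ share a row or a column. It follows that $\Gamma_z$ is contained in a single row or a single column.

Call a block $(i,j)$ \emph{horizontal} if some $\Gamma_z$ contains blocks $(i_1,j)$ and $(i_2,j)$ with $i_1<i<i_2$. Call it \emph{vertical} if some $\Gamma_{z'}$ contains blocks $(i,j_1)$ and $(i,j_2)$ with $j_1<j<j_2$. No block is of both kinds. Indeed, \eqref{order} applied to $(i_1,j)$ and $(i,j_2)$ would give $z<z'$, while \eqref{order} applied to $(i,j_1)$ and $(i_2,j)$ would give $z'<z$.

For each row, let its horizontal blocks form one part. For each column, let its non-horizontal blocks form one part. Then (a) holds. If $\Gamma_z$ lies in a row, all its blocks except possibly the first and the last are horizontal, so they belong to one part. If $\Gamma_z$ lies in a column, all its blocks except possibly the first and the last are vertical. They are therefore not horizontal, and again belong to one part. This proves (b).
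\end{proof}

The last ingredient is a known inequality for partitions into rectangles; see \cite{RZ}. We include its short proof.

\begin{lemma}\label{rect}
Suppose that $(X,Y)$ takes values in a disjoint union of finitely many product sets, and let $B$ be the index of the set containing $(X,Y)$. Then $I(X;B)+I(Y;B)\ge H(B)$.
\end{lemma}

\begin{proof}
Given $B$, choose $X^*$ and $Y^*$ independently from the conditional distributions of $X$ and $Y$. The pair $(X^*,Y^*)$ lies in the product set with index $B$, and hence determines $B$. Thus
\[
H(X)+H(Y)\ge H(X^*,Y^*)=H(B)+H(X\mid B)+H(Y\mid B),
\]
which is the required inequality.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{mainthm}.}
Let $B$ be the part from Lemma~\ref{partition} that contains $T$. Each part has probability at most $2/L$. By \eqref{par},
\[
H(B)\ge\log(L/2)>\frac2\eta\log12 .
\]
Conditioning on whether $T\in E$, and using \eqref{exc} and Lemma~\ref{partition}(b), we obtain
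\[
H(B\mid Z)\le\log2+\log3+\frac3L\log(2L)\le\log12 .
\]
Hence $H(B\mid Z)<\frac\eta2H(B)$.

On the other hand, a set of blocks in one row or one column is a product set in the $(X,Y)$-plane. So Lemma~\ref{extremal}(c) and Lemma~\ref{rect} give
\[
H(B)\ge(1-\delta)H(B)+(1+\eta)\delta\,I(Z;B).
\]
Therefore $I(Z;B)\le H(B)/(1+\eta)$, and
\[
H(B\mid Z)\ge\frac{\eta}{1+\eta}H(B)\ge\frac\eta2H(B).
\]
This contradiction proves the theorem. \qed

\section{Proof of Theorem~\ref{packthm}}

Write $\B=\B(k_1,\dots,k_n)$. If $C$ is the set of centers of a packing by $\B$, then for $i\ne j$ two distinct centers cannot differ by
\begin{equation}\label{forbid}
\alpha e_i-\beta e_j\qquad\text{with }0\le\alpha\le k_i,\ 0\le\beta\le k_j .
\end{equation}
Indeed, if $p'-p$ has this form, then $p+\alpha e_i=p'+\beta e_j$ lies in both translates.

We first prove the upper bound. Put $c=k_1+1$, $a=k_2+1$ and $b=k_3+1$, and partition $\Z^n$ into translates of
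\[
\{0,\dots,k_1\}\times\{0,\dots,k_2\}\times\{0,\dots,k_3\}\times\{0\}^{n-3}.
\]
By \eqref{forbid}, the centers in any one of these boxes form a monotone set. Theorem~\ref{mainthm}, applied with the direction $e_1$ as the third coordinate, bounds their number. Since $|\B|\le nc$, the density of the packing is at most
\[
nc\cdot\frac{(ab)^{1-\delta}c^{(1+\eta)\delta}}{abc}=n\left(\frac{c^{1+\eta}}{ab}\right)^{\delta}.
\]

For the lower bound, let $u_j=1+(j-2)\,n!\,k_2$ for $2\le j\le n$. These integers are pairwise coprime, since each is coprime to $n!\,k_2$ and every prime factor of a difference of two of them divides $n!\,k_2$. Define
\[
\varphi(x_1,\dots,x_n)=x_1-\sum_{j=2}^nu_jx_j .
\]
If $\alpha u_i=\beta u_j$ with $2\le i<j$ and $\alpha\ge 1$, then $u_j\mid\alpha$, so $\alpha>k_2\ge k_i$. Hence $\varphi$ is injective on $\B$. Moreover, $\varphi(\B)\subseteq[-k_3u_n,k_1]$. Thus $\varphi$ remains injective on $\B$ modulo $m=k_1+k_3u_n+1$, and its kernel modulo $m$ defines a lattice packing of density
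\[
\frac{|\B|}{m}\ge\frac{k_1}{k_1+k_3u_n}\ge\frac{k_1}{k_1+n\cdot n!\,k_2k_3}.
\]

Finally, fix $n$ and let $k_1\to\infty$. If $k_2k_3\le k_1^{1+o(1)}$, the lower bound is $k_1^{-o(1)}$. Otherwise there is an $\eta\in(0,1]$ such that $k_2k_3\ge k_1^{1+2\eta}$ along a subsequence, and there the upper bound is $O(k_1^{-\eta\delta})$. \qed

\section{Proof of Theorem~\ref{tilethm}}

Throughout this section, $C$ is the set of centers of a tiling by $\B=\B(n,1,k,0)$, and $N=|\B|=nk+1$. Note that $C$ has density $1/N$.

\medskip

\noindent\textit{Proof of Theorem~\ref{tilethm}(a).}
Put $u=k+1$. For $i\ne j$ and $w\in\Z^n$, let $M=M_{ij}(w)$ be the number of centers in the square $\{w+\alpha e_i+\beta e_j:0\le\alpha,\beta\le k\}$. We average over the ordered pairs $(i,j)$ and over $w\in[-R,R]^n$, and let $R\to\infty$. The average of $M$ tends to $x=u^2/N$.

By \eqref{forbid}, two centers in a common square can be written as $c$ and $c+\alpha e_i+\beta e_j$ with $1\le\alpha,\beta\le k$. For given $(i,j)$, such a pair lies in $(u-\alpha)(u-\beta)$ squares. Counting both orders of the two centers and both orders of $i,j$, its total contribution to $\sum M(M-1)$ is
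\[
4(u-\alpha)(u-\beta)\le2(u-\alpha)^2+2(u-\beta)^2 .
\]
For fixed $c$, $i$ and $\alpha$, there is at most one pair $(j,\beta)$ with $j\ne i$, $1\le\beta\le k$ and $c+\alpha e_i+\beta e_j\in C$, since two such centers would differ by a vector of the form \eqref{forbid}. Hence the pairs with a given lower center $c$ contribute at most
\[
2n\sum_{\alpha=1}^k(u-\alpha)^2<\frac{2nu^3}{3}.
\]
By convexity,
\[
x^2-x<\frac1{n(n-1)}\cdot\frac1N\cdot\frac{2nu^3}{3}=\frac{2ux}{3(n-1)} .
\]
As $x\ge u/n$, we obtain $u\bigl(\frac1n-\frac2{3(n-1)}\bigr)<1$. For $n\ge4$, this is the stated bound. \qed

\medskip

For part (b), we extract a vanishing sum of roots of unity from the tiling. The first step below is the standard dilation argument \cite{Sz,Tij}; see \cite{HK} for its polynomial form.

\begin{lemma}\label{roots}
Let $\ell$ be a prime divisor of $N$. There exist $e\ge1$ and $s_1,\dots,s_n\in\Z_{\ell^e}$ such that the multiset
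\[
\{0\}\cup\{ms_i:\ 1\le i\le n,\ 1\le m\le k\}
\]
is invariant under translation by the subgroup of order $\ell$.
\end{lemma}

\begin{proof}
Let the ring $\Lambda=\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$ act on integer-valued functions on $\Z^n$ by $(x^bh)(w)=h(w-b)$. Let $\chi$ be the indicator function of $C$, and put $P_q=\sum_{b\in\B}x^{qb}$. Then $P_1\chi=1$.

We claim that $P_q\chi=1$ for every positive $q$ coprime to $N$. Suppose that $P_q\chi=1$, and let $p\nmid N$ be a prime. Then
\[
P_{pq}\chi\equiv P_q^{\,p}\chi=N^{p-1}\equiv1\pmod p,
\]
so $P_{pq}\chi\ge1$ everywhere. Since $P_1(P_{pq}\chi)=N$, equality holds everywhere. The claim follows by induction.

Let $J$ be the ideal of all $g\in\Lambda$ for which $g\chi$ is constant. If $g\chi=\gamma$, then $g(1,\dots,1)=gP_1\chi=N\gamma$. Thus $J$ is contained in the maximal ideal $\mathfrak m=\{g:\ \ell\mid g(1,\dots,1)\}$. Choose a prime ideal $\mathfrak p\subseteq\mathfrak m$ that is minimal over $J$. The elements of $\mathfrak p$ are zero divisors modulo $J$, whereas $\Lambda/J$ is torsion-free as an additive group. Hence $\Lambda/\mathfrak p$ is a domain of characteristic $0$.

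The images $z_i$ of the $x_i$ in this domain generate a finitely generated group of units, all congruent to $1$ modulo $\mathfrak m$. If an element $\omega$ of this group has prime order $p$, then reducing $1+\omega+\dots+\omega^{p-1}=0$ modulo $\mathfrak m$ gives $p=\ell$. So the group has the form $\langle\xi\rangle\times F$, where $\xi$ has order $\ell^e$ for some $e\ge0$ and $F$ is torsion-free. Write $z_i=\xi^{s_i}w_i$ with $w_i\in F$.

For every $j\ge0$, the polynomial $P_q$ with $q=1+jN\ell^e$ lies in $J$. Therefore,
\[
\sum_{b\in\B}\xi^{\,s\cdot b}\,w^b\bigl(w^{bN\ell^e}\bigr)^j=0\qquad\text{for all }j\ge0,
\]
where $s=(s_1,\dots,s_n)$. Distinct elements of $F$ have distinct $N\ell^e$-th powers. By the Vandermonde determinant, the sum of $\xi^{s\cdot b}$ over those $b$ with a given value of $w^b$ is $0$. Adding these sums gives $\sum_{b\in\B}\xi^{s\cdot b}=0$. In particular $e\ge1$, and the $\ell^e$-th cyclotomic polynomial divides the generating polynomial of the multiset. This is the required invariance.
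\end{proof}

\noindent\textit{Proof of Theorem~\ref{tilethm}(b).}
Let $\ell>k$ be a prime divisor of $N$. Take $s_1,\dots,s_n$ from Lemma~\ref{roots}, and let $K\le\Z_{\ell^e}$ be the subgroup of order $\ell$. Suppose that $n_0$ of the $s_i$ are $0$ and that $n_1$ of them lie in $K\setminus\{0\}$.

Every $m\in S(k)$ is invertible modulo $\ell^e$. So $0$ has multiplicity $\lambda=1+kn_0$ in the multiset, and $K\setminus\{0\}$ has total multiplicity $kn_1$. By invariance, every element of $K$ has multiplicity $\lambda$, whence $kn_1=\lambda(\ell-1)$. Since $\gcd(\lambda,k)=1$, it follows that $\ell\equiv1\pmod k$.

If $N\ne\ell$, then $\ell$ and $N/\ell$ are both greater than $1$ and congruent to $1$ modulo $k$. Thus $nk+1\ge(k+1)^2$, that is, $k\le n-2$.

If $N=\ell$, the multiset has only $\ell$ members, so it contains each element of $K$ exactly once. Then $S(k)$ splits $K$, and Theorem~\ref{stein} gives $k\le n-2$. \qed

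\end{document}
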